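# Large-data global well-posedness and scattering for the two-dimensional Schrödinger equation with Moser–Trudinger nonlinearity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the defocusing equation $i\partial_tu+\Delta u=(e^{4\pi|u|^2}-1)u$ is globally well-posed in $H^1(\mathbb R^2)$ and that every solution scatters, with no assumption of size or symmetry. Global existence was previously known for Hamiltonian at most $1$. We also prove global well-posedness for all $H^1$ data on flat tori and on Zoll surfaces, including the sphere, where the known large-data results were probabilistic. The main step is an $L^2$ stability estimate that requires only an energy bound on one of the two solutions.

## 1. Introduction

Let $M$ be $\mathbb R^2$ or a smooth closed Riemannian surface. We study
$$
i\partial_tu+\Delta u=F(u),\qquad F(z)=f(|z|^2)z,\qquad f(s)=\lambda(e^{\beta s}-1-\sigma\beta s),\tag{1.1}
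$$
where $\lambda,\beta>0$ and $\sigma\in\{0,1\}$. Put
$$
G(z)=\int_0^{|z|^2}f(s)\,ds,\qquad H(u)=\int_M|\nabla u|^2+G(u),\qquad \mathcal E(u)=\|u\|_2^2+H(u).
$$
A *solution* on an interval $I$ is a function $u\in C(I;H^1)$ satisfying (1.1) in the sense of distributions.

### Previous results

On $\mathbb R^2$, normalize $\lambda=1$ and $\beta=4\pi$.

- Nakamura and Ozawa [NO] treated small data.
- Colliander, Ibrahim, Majdoub and Masmoudi [CIMM] proved global well-posedness for $H(u_0)\le1$, the threshold given by the sharp Moser–Trudinger inequality. They called the regime $H(u_0)>1$ *supercritical*, and showed that the solution map is not uniformly continuous on bounded sets there.
- Ibrahim, Majdoub, Masmoudi and Nakanishi [IMMN] proved scattering for $\sigma=1$ and $H<1$. Bahouri, Ibrahim and Perelman [BIP] reached $H=1$ for radial data. Wang [Wa] and Azzam [Az] treated $\sigma=0$ below the threshold.

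On closed manifolds, Casteras and Monsaingeon [CM] considered $i\partial_tu=(-\Delta)^\alpha u+2\beta ue^{\beta|u|^2}$. Their energy-critical case $d=2$, $\alpha=1$ is (1.1) after multiplication by $e^{2i\beta t}$. In that case they obtained global well-posedness almost surely with respect to an invariant measure on $H^s$, $s>1$, and random weak solutions without uniqueness in $H^1$. Longmou-Moffo and Sy [LS] recently obtained almost sure existence, uniqueness and continuity in $H^1$, again for a specially constructed measure.

For the corresponding *wave* equation, Struwe [St] proved global regularity for arbitrary smooth data. To our knowledge, the Schrödinger analogue has remained open, even for smooth data.

### New results

The only special property of $M$ that we use for global existence is one scale-invariant Strichartz estimate. With $P_{\le k}=\mathbf 1_{[0,2^k]}(\sqrt{-\Delta})$, we assume that for some $p\in[4,\infty)$,
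$$
\|e^{it\Delta}P_{\le k}g\|_{L^p([0,1]\times M)}\lesssim 2^{k(1-4/p)}\|g\|_2\qquad(k\ge0).\tag{S}
$$

**Theorem 1.** *Let $M$ be $\mathbb R^2$, a flat torus, a Zoll surface, or any other closed surface satisfying (S). Let $\lambda,\beta>0$ and $\sigma\in\{0,1\}$.*

*(a) Every $u_0\in H^1(M)$ gives rise to a unique global solution $u\in C(\mathbb R;H^1)$. It conserves mass and Hamiltonian. For each $T$, the solution map $H^1\to C([-T,T];H^1)$ is Lipschitz in a neighbourhood of each datum. If $u_0\in H^s$ with $s>1$, then $u\in C(\mathbb R;H^s)$.*

*(b) If $M=\mathbb R^2$, then $u\in L^4(\mathbb R;W^{1,4})$, and there are $u_\pm\in H^1$ such that*
$$
\|u(t)-e^{it\Delta}u_\pm\|_{H^1}\to0\qquad(t\to\pm\infty).
$$

The neighbourhoods in (a) depend on the datum and not only on its norm, so there is no conflict with the instability result of [CIMM]. We do not know whether (S) holds on every closed surface.

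Replacing $u$ by $\sqrt\beta\,u$, **we assume $\beta=1$ from now on.** Part (a) follows from the next estimate.

**Theorem 2.** *Let $M$ be as in Theorem 1. For every $E\ge1$ there is $\eta(E)>0$ with the following property. If $u,w$ are solutions on a compact interval $I$ and*
$$
\sup_I\mathcal E(u)\le E,\qquad \sup_I\|w\|_{H^1}^2\le E,\qquad \int_Ie^{64\|w(t)\|_\infty^2}\,dt\le\eta(E),
$$
*then*
$$
\max_I\|u-w\|_2^2\le2\min_I\|u-w\|_2^2 .
$$

### Idea of the proof

If $u$ blew up at time $T^*$, we could solve backwards from an $L^2$ limit of $u(t)$ as $t\to T^*$. Theorem 2 identifies that solution with $u$, which is a contradiction.

To prove Theorem 2 we bound the space-time integral of $|u||F(u)|$ over the region where $u$ is large. Three facts are used.

1. A bounded $H^1$ function reaches height $A$ only if at least $cA^2$ dyadic frequencies contribute. A typical one has size $1/A$ and $H^1$ norm $O(1/A)$.
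2. By (S), such a frequency can be that large on only boundedly many parabolic cylinders of its own scale $r$, until the nonlinearity has changed it. Changing it costs about $r^2$ in $\iint|u||F(u)|$.
3. By a virial identity and the defocusing sign, the relevant part of each cylinder carries only $A^{-1/2}r^2$ of this integral.

The integral is therefore bounded by a small multiple of itself plus a harmless term.

Ruling out blowup through the vanishing of mass is familiar from Kenig–Merle [KM]. Morawetz estimates localized in space or frequency go back to Bourgain [B3] and to Colliander–Keel–Staffilani–Takaoka–Tao [CKSTT]. We use neither induction on energy nor concentration compactness.

Throughout, constants may depend on $M$ and $\lambda$. From Section 4 on they may also depend on the energy bound $E$.

## 2. Linear estimates

Let $P_0=P_{\le0}$, $P_k=P_{\le k}-P_{\le k-1}$ and $P_{>k}=1-P_{\le k}$. For $0<r\le1$ let $S_r=e^{r^2\Delta}$. This operator has a positive symmetric kernel of integral one and satisfies the standard bounds
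$$
\|S_r\|_{1\to2}=\|S_r\|_{2\to\infty}\lesssim r^{-1},\quad
\|\nabla S_rg\|_\infty\lesssim r^{-1}\|g\|_{H^1},\quad
\|(1-S_r)g\|_2\le r\|\nabla g\|_2.\tag{2.1}
$$
Factoring $P_{\le k}$ through $S_{2^{-k}}$ gives
$$
\|P_{\le k}\|_{1\to2}=\|P_{\le k}\|_{2\to\infty}\lesssim2^k,\qquad \|\nabla P_{\le k}\|_{2\to\infty}\lesssim4^k.\tag{2.2}
$$
Set $b_k(g)=2^k\|P_kg\|_2$. For any finite set $\mathcal N$ of indices,
$$
\|P_kg\|_\infty\lesssim b_k(g),\qquad \sum_kb_k(g)^2\lesssim\|g\|_{H^1}^2,\qquad
\sum_{k\in\mathcal N}\|P_kg\|_\infty\lesssim\sqrt{\#\mathcal N}\,\|g\|_{H^1}.\tag{2.3}
$$
Also, for $K\ge1$,
$$
\|S_{2^{-k}/K}\,g-P_{\le k}g\|_\infty\lesssim(1+\log K)\|g\|_{H^1}.\tag{2.4}
$$
Indeed, on the $j$-th dyadic block the symbol of the difference is $O(4^{j-k})$ if $j\le k$, and $O(\min(1,K2^{k-j}))$ if $j>k$.

### Verification of (S)

Write $N=2^k$. On $\mathbb R^2$, (S) is the Strichartz estimate with $p=4$.

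On a flat torus, in coordinates $x\in(\mathbb R/2\pi\mathbb Z)^2$, the symbol of $-\Delta$ is a positive definite quadratic form in $(n_1,n_2)$. Fix $n_2$. The sum over $n_1$ is then a free wave on the circle, up to a unimodular factor, a rescaling of time and a time-dependent translation. We use Bourgain's estimate [B2]
$$
\Big\|\sum_{|n|\le N}c_ne^{i(nx-n^2t)}\Big\|_{L^8(\mathbb T^2)}\lesssim N^{1/8}\|c\|_{\ell^2}.
$$
Bernstein's inequality in $x_1$ and Cauchy–Schwarz in $n_2$ give $\|e^{it\Delta}P_{\le k}g\|_{L^8_tL^\infty_x}\lesssim N^{3/4}\|g\|_2$. Together with conservation of the $L^2$ norm, this is (S) with $p=10$.

On a Zoll surface whose geodesics have period $2\pi$, the spectrum of $-\Delta$ lies within bounded distance of $\{(n+\alpha/4)^2:n\ge0\}$ for some integer $\alpha\ge0$. This is due to Weinstein and Colin de Verdière; see [BGT]. Thus
$$
-\Delta=\sum_n(n+\alpha/4)^2\Pi_n+B,
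$$
where the $\Pi_n$ are orthogonal cluster projections and $B$ is a bounded function of $\Delta$. We use the estimates of Bourgain [B1] and Sogge [So]:
$$
\Big\|\sum_{0\le m\le N}c_me^{im^2t}\Big\|_{L^6(\mathbb T)}\lesssim N^{1/6}\|c\|_{\ell^2},\qquad \|\Pi_n\|_{2\to6}\lesssim(1+n)^{1/6}.
$$
Apply the first at each fixed $x$ with $m=4n+\alpha$, then Minkowski's inequality and the second. This gives (S) with $p=6$ for the operator without $B$. Duhamel's formula restores $B$.

### Two consequences of (S)

**Lemma 3.** *Let $|I|\le3$, $r=2^{-k}$, $b_k(g)\le b$ and $0<\theta\le b$. Put $z(t)=e^{i(t-t_0)\Delta}P_kg$. Then $\{(t,x)\in I\times M:|z|\ge\theta\}$ is covered by $O((b/\theta)^{p+3})$ cylinders $J\times B(y,r)$, where $J\subset I$ is an interval and $|J|\le2r^2$.*

*Proof.* Choose a maximal $r$-separated subset $\{(t_i,x_i)\}$ of this set for the metric $\max(|t-t'|^{1/2},d(x,x'))$. The balls of radius $r$ about these points give the cover.

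By (2.2), $|\nabla z|\lesssim b/r$ and $|\partial_tz|\lesssim b/r^2$. Hence $|z|\ge\theta/2$ on the disjoint sets
$$
\{|t-t_i|\le c(\theta/b)r^2,\ d(x,x_i)\le c(\theta/b)r\},
$$
each of measure $\gtrsim(\theta/b)^3r^4$. By (S), $\iint|z|^p\lesssim b^pr^4$ on any time interval of bounded length. The count follows. ∎

**Lemma 4.** *There is $c_0>0$ such that the following holds. If $|I|\le3$, $t_0\in I$, $i\partial_th+\Delta h=\Phi$ and $\|h(t_0)\|_{H^1}+\|\Phi\|_{L^1(I;H^1)}\le1$, then*
$$
\int_Ie^{c_0\|h(t)\|_\infty^2}\,dt\lesssim1.
$$
*If these two norms are merely finite, then $\int_Ie^{b\|h(t)\|_\infty^2}dt<\infty$ for every $b$.*

*Proof.* Suppose first that $\Phi=0$. By Lemma 3, $\|P_kh(t)\|_\infty\le k^{-2}$ outside a set of times of measure $O(k^{2p+6}4^{-k})$. Use this for $k>n$ and (2.3) for $k\le n$. It follows that $\|h(t)\|_\infty\lesssim\sqrt n$ outside a set of measure $O(2^{-n})$, for each $n\ge1$. This proves the bound.

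In general, Duhamel's formula bounds $\|h(t)\|_\infty$ by an average, of total weight at most one, of sup norms of free waves of unit $H^1$ norm. Jensen's inequality then applies.

For the last assertion, apply the bound to a large multiple of $P_{>k}h$ with $k$ large, and note that $P_{\le k}h$ is bounded. ∎

## 3. Local theory

The function $G$ is convex, and
$$
|DF(z)|\lesssim|z|^2e^{|z|^2},\qquad |D^2F(z)|\lesssim e^{2|z|^2}.
$$
For $|z|\ge1$ we have $G(z)\approx e^{|z|^2}$ and $|F(z)|\approx|z|e^{|z|^2}$.

Trudinger's inequality states that, for some $c>0$, $\int(e^{c|g|^2}-1)\lesssim1$ whenever $\|g\|_{H^1}\le1$. Splitting $g=P_{\le k}g+P_{>k}g$ shows that, for every $b$,
$$
\int(e^{b|g|^2}-1)\ \text{ is bounded on compact subsets of }H^1.\tag{3.1}
$$
So every solution has $F(u)\in C_tL^2$, obeys Duhamel's formula and conserves mass. Moreover $\mathcal E(u)$ and $\int(1+|u|)|F(u)|$ are bounded on compact time intervals.

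Call a solution *regular* if $F(u)\in L^1_{\rm loc}H^1$. By Lemma 4, a regular solution satisfies
$$
e^{b\|u(t)\|_\infty^2}\in L^1_{\rm loc}\quad\text{for all }b.\tag{3.2}
$$
A large-data local theory on $\mathbb R^2$ is known; see the remarks in [CIMM, §1.4]. We include a proof that covers our setting.

**Lemma 5.** *For each $g\in H^1$ there are $T>0$ and an $H^1$ ball about $g$ such that each datum in the ball has a regular solution on $[-T,T]$. The resulting map into $C([-T,T];H^1)$ is Lipschitz. Regular solutions conserve $H$.*

*Proof.* With $m=\max(\|u\|_\infty,\|\tilde u\|_\infty)$,
$$
\|F(u)\|_{H^1}\lesssim\|u\|_\infty^2e^{\|u\|_\infty^2}\|u\|_{H^1},\tag{3.3}
$$
$$
\|F(u)-F(\tilde u)\|_{H^1}\lesssim e^{2m^2}\big(\|u-\tilde u\|_{H^1}+\|u-\tilde u\|_\infty\|u\|_{H^1}\big).
$$
Let $T\le1$, $\|u_0-g\|_{H^1}\le\delta$ and $\|\Phi\|_{L^1([-T,T];H^1)}\le\delta$. Let $u$ solve the linear equation with datum $u_0$ and forcing $\Phi$. Define $\tilde u$ in the same way from $\tilde u_0,\tilde\Phi$.

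For small fixed $\delta$, Lemma 4 applied to $e^{it\Delta}g$ and to the remainders gives $\int_{-T}^Te^{8m^2}dt\le C(g)$. Hence $\|e^{2m^2}\|_{L^2_t}\le C(g)T^{1/4}$. Lemma 4 also gives
$$
\|u-\tilde u\|_{L^\infty H^1\cap L^2L^\infty}\lesssim\|u_0-\tilde u_0\|_{H^1}+\|\Phi-\tilde\Phi\|_{L^1H^1}.
$$
For small $T$, the map $\Phi\mapsto F(u)$ is therefore a contraction of the $\delta$-ball of $L^1H^1$, and it is Lipschitz in $u_0$.

For a regular solution,
$$
\frac d{dt}\|\nabla u\|_2^2=2\operatorname{Im}\int\nabla F(u)\cdot\nabla\bar u=-\frac d{dt}\int G(u).
$$
To justify this, differentiate the same quantities for $S_ru$ and let $r\to0$. Since $\|S_ru\|_\infty\le\|u\|_\infty$, (3.2) and dominated convergence give $F(S_ru)\to F(u)$ in $L^1_{\rm loc}H^1$. ∎

## 4. A localized virial estimate

Let $\chi(s)=\min(s_+,1)$. For $a\ge1$, split the nonlinearity by amplitude:
$$
F_a^\sharp(z)=\chi(|z|-a)F(z),\qquad F_a^\flat=F-F_a^\sharp.
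$$
Then $F^\flat_a(0)=0$ and
$$
\operatorname{Lip}(F_a^\flat)\lesssim(a+1)^2e^{(a+1)^2}\lesssim e^{2a^2}.\tag{4.1}
$$

**Lemma 6.** *Let $0<r\le1$ and $K\ge1$. Let $u$ be a solution with $\mathcal E(u)\le E$ on an interval $J$ of length at most $2r^2$. Let $a(t)\ge a_0\ge1$ be measurable. Write*
$$
F^\sharp=F^\sharp_{a(t)}(u),\quad F^\flat=F^\flat_{a(t)}(u),\quad \ell=S_{r/K}u,\quad
\omega(J)=\int_J\big(\|F^\sharp\|_1+r^2\|F^\flat\|_{H^1}\big)dt.
$$
*Then for every $y\in M$,*
$$
\int_J\int_{B(y,r)}|F^\sharp|\,(|u|-|\ell|)_+\lesssim r^2\Big(\frac1K+\frac1{a_0}+r\Big)+K\omega(J)+r\int_J\int_M|F^\sharp||u|.\tag{4.2}
$$

*Proof.* **The weight.** Let $d=d(x,y)$ and $\psi=r\sqrt{r^2+d^2}$. If $M$ is closed, multiply $\psi$ by a smooth cutoff equal to $1$ for $d\le d_0$ and to $0$ for $d\ge2d_0$, where $d_0=d_0(M)$ is small. Then
$$
|\nabla\psi|\lesssim r,\quad|\Delta\psi|\lesssim1,\quad|\Delta^2\psi|\lesssim r^{-2},\quad
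\nabla^2\psi\ge-Cr,\quad\Delta\psi\ge c\mathbf 1_{B(y,r)}-Cr.\tag{4.3}
$$
The upper bounds follow in normal coordinates. For the lower bounds, note that $d$ is convex where the cutoff equals $1$. There $\psi$ is an increasing function of $d$, with second derivative $r^3(r^2+d^2)^{-3/2}$. Elsewhere all derivatives of $\psi$ are $O(r)$.

**The identity.** Put $S=S_{r/K}$ and $h=u-\ell$. Then
$$
i\partial_th+\Delta h=\Psi:=F^\sharp-SF^\sharp+(1-S)F^\flat.
$$
Let $\mathcal Ah=\nabla\psi\cdot\nabla h+\frac12(\Delta\psi)h$. By (2.1) and (4.3),
$$
\|h\|_2\lesssim r/K,\qquad\|\nabla h\|_2\lesssim1,\qquad\|\mathcal Ah\|_2\lesssim r,\qquad\|\nabla\ell\|_\infty\lesssim K/r.
$$
So $\mathcal V(t)=\operatorname{Im}\int\bar h\,\nabla\psi\cdot\nabla h$ satisfies $|\mathcal V|\lesssim r^2/K$.

Since $\mathcal A$ is skew-symmetric, $\mathcal V'=2\operatorname{Im}\int\partial_t\bar h\,\mathcal Ah$. Integration by parts gives
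$$
\mathcal V'=2\int\nabla^2\psi(\nabla h,\nabla\bar h)-\frac12\int(\Delta^2\psi)|h|^2+2\operatorname{Re}\int\bar\Psi\,\mathcal Ah.\tag{4.4}
$$
This is valid for $h\in C_tH^1$ and $\Psi\in C_tL^2$: apply it to $S_\varepsilon h$ and let $\varepsilon\to0$.

**Error terms.** The first two terms of (4.4) are bounded below by $-C(r+K^{-2})$. By (2.1), the contribution of $-SF^\sharp+(1-S)F^\flat$ has absolute value at most
$$
Cr\big(\|SF^\sharp\|_2+\|(1-S)F^\flat\|_2\big)\lesssim K\|F^\sharp\|_1+r^2\|F^\flat\|_{H^1}.
$$
The remaining contribution is
$$
2\operatorname{Re}\int\overline{F^\sharp}\,\nabla\psi\cdot\nabla u
-2\operatorname{Re}\int\overline{F^\sharp}\,\nabla\psi\cdot\nabla\ell
+\int\Delta\psi\,\operatorname{Re}(\overline{F^\sharp}h).\tag{4.5}
$$
At a fixed time let $G^\sharp(z)=2\int_0^{|z|}F_a^\sharp(s)\,ds$. Then
$$
0\le G^\sharp(z)\le\chi(|z|-a)G(z)\lesssim|F_a^\sharp(z)|,
$$
and $G^\sharp(u)\in W^{1,1}$ by (3.1). The first term of (4.5) equals $-\int(\Delta\psi)G^\sharp(u)$, which is $O(\|F^\sharp\|_1)$. The second is $O(K\|F^\sharp\|_1)$.

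**The main term.** Since $F^\sharp$ is a nonnegative multiple of $u$,
$$
|F^\sharp|(|u|-|\ell|)\le\operatorname{Re}(\overline{F^\sharp}h)\le|F^\sharp|\big(2|u|+(|\ell|-|u|)_+\big).
$$
Write $\Delta\psi=\varphi-Cr$ with $c\mathbf 1_{B(y,r)}\le\varphi\lesssim1$. We obtain
$$
\Delta\psi\,\operatorname{Re}(\overline{F^\sharp}h)\ge|F^\sharp|\Big(c\mathbf 1_{B(y,r)}(|u|-|\ell|)_+-C(|\ell|-|u|)_+-Cr|u|\Big).
$$
Where $F^\sharp\ne0$ and $|\ell|\ge|u|+1$, we have $|\ell|\ge a_0+1$ and
$$
|F^\sharp||\ell|\lesssim|\ell|^2e^{(|\ell|-1)^2}\lesssim a_0^{-1}G(\ell).
$$
Jensen's inequality gives $\int G(\ell)\le\int G(u)\le E$. Hence
$$
\int|F^\sharp|(|\ell|-|u|)_+\lesssim\|F^\sharp\|_1+a_0^{-1}.
$$
Integrating (4.4) over $J$ now gives (4.2). ∎

## 5. The nonlinearity at large amplitude

**Proposition 7.** *For each $E\ge1$ there is $R_0=R_0(E)$ with the following property. Let $u$ be a solution on a compact interval $I$ with $\mathcal E(u)\le E$. Let $k_0\ge0$ be an integer, let $R_1\ge R_0$, and let $R(t)$ be measurable with*
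$$
R(t)\ge\max\big(R_1,\,4\|P_{\le k_0}u(t)\|_\infty\big),\qquad\int_Ie^{2R(t)^2}dt\le1.
$$
*Then*
$$
Z:=\int_I\int_M|F^\sharp_{R(t)}(u)|\,|u|\;\lesssim\;R_1^{-1/2}\,4^{-k_0}.
$$

*Proof.* Note that $|I|\le1$, and that $Z<\infty$ by (3.1). Define a measure on $I\times M$ by
$$
d\nu=|F^\sharp_{R(t)}(u)||u|\,dx\,dt.
$$
It is carried by the union of the sets
$$
\Omega_A=\{(t,x):|u|\ge R(t),\ A\le|u|<2A\},
$$
where $A>R_1/2$ is a power of two. We prove that
$$
\nu(\Omega_A)\lesssim A^{-1/2}(Z+4^{-k_0}).\tag{5.1}
$$
Summing in $A$ gives $Z\le CR_1^{-1/2}(Z+4^{-k_0})$, and the proposition follows if $R_0$ is large. Below, $A$ is large in terms of $E$.

**Step 1: many frequencies contribute at each point.** Put
$$
k_1=k_0+\lfloor\gamma A^2\rfloor,\qquad k_2=k_0+4A^2.
$$
By (2.3), we can fix $\gamma=\gamma(E)\in(0,1)$ so that $\sum_{k_0<k\le k_1}\|P_ku(t)\|_\infty\le A/8$.

At each time, the set where $|P_{>k_2}u|\ge1$ has measure $O(4^{-k_2})$. Its contribution to $\nu(\Omega_A)$ is therefore
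$$
\lesssim A^2e^{4A^2}4^{-k_2}\lesssim e^{-A^2}4^{-k_0}.
$$
At any other point $(t,x)\in\Omega_A$,
$$
|P_{\le k_1}u|\le\tfrac14|u|+\tfrac18A\le\tfrac38|u|,\qquad|P_{\le k_2}u|>\tfrac12|u|.
$$
Let $k_*\in(k_1,k_2]$ be the first index with $|P_{\le k_*}u|>\frac12|u|$ at this point. Since $|P_ku|\lesssim1$,
$$
\sum_{k_1<k\le k_*}|P_ku|\ge A/8,\qquad|P_{\le k}u|\le\tfrac23|u|\quad(k_1<k\le k_*).
$$

Let $\theta=1/(128A)$ and $b_k(t)=b_k(u(t))$. The terms of this sum with $|P_ku|<\theta$ total at most $4A^2\theta=A/32$. By (2.3), the terms with $b_k(t)>D/A$ total at most $C(A/D)\sum_kb_k(t)^2$. This is at most $A/32$ for a fixed large $D=D(E)\ge1$.

The other terms total at least $A/16$, and each is $O(1/A)$. So there are $\gtrsim A^2$ of them. For each of these $k$, the point lies in
$$
V_k=\Big\{(t,x)\in\Omega_A:\ |P_ku|\ge\theta,\ \ b_k(t)\le D/A,\ \ |P_{\le k}u|\le\tfrac23|u|\Big\}.
$$
Consequently
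$$
\nu(\Omega_A)\lesssim e^{-A^2}4^{-k_0}+A^{-2}\sum_{k_1<k\le k_2}\nu(V_k).
$$
The sum has at most $4A^2$ terms. It thus suffices to prove, for each fixed $k\in(k_1,k_2]$, that
$$
\nu(V_k)\lesssim A^{-1/2}(Z+4^{-k_0}).\tag{5.2}
$$

**Step 2: the total forcing at this scale.** Set
$$
r=2^{-k},\qquad a_0=\tfrac12\sqrt\gamma\,A,\qquad a(t)=\max(R(t),a_0),\qquad K=A^{1/2}.
$$
Define $F^\sharp,F^\flat,\ell,\omega$ as in Lemma 6. We have $|F^\sharp||u|\,dx\,dt\le d\nu$ everywhere. Equality holds on $\Omega_A$, because $|u|\ge a_0+1$ there.

Since $|u|\ge a_0$ wherever $F^\sharp\neq0$, and by (4.1),
$$
\int_I\|F^\sharp\|_1\,dt\lesssim Z/A,\qquad
\int_I\|F^\flat\|_{H^1}\,dt\lesssim\int_I\big(e^{2R^2}+e^{2a_0^2}\big)dt\lesssim e^{\gamma A^2/2}.
$$
Also $r^2\le4^{-k_0}e^{-\gamma A^2}$. Therefore
$$
r^2+A\,\omega(I)\lesssim Z+4^{-k_0},\qquad r\lesssim A^{-1/2}.\tag{5.3}
$$

**Step 3: covering $V_k$.** Partition $I$ into $n$ intervals $I'$ with $\omega(I')\le\kappa r^2/A$, where $\kappa>0$ is a small constant. We can take $n\le1+A\omega(I)/(\kappa r^2)$, so
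$$
nr^2\lesssim Z+4^{-k_0}.\tag{5.4}
$$
If $I'\times M$ meets $V_k$, choose $t'\in I'$ with $b_k(t')\le D/A$. By (2.2), the operator $e^{it\Delta}P_k$ maps $L^1$ to $L^\infty$ with norm $O(r^{-2})$, and $H^1$ to $L^\infty$ with norm $O(1)$. For $t\in I'$ and $\kappa$ small, Duhamel's formula gives
$$
\|P_ku(t)-e^{i(t-t')\Delta}P_ku(t')\|_\infty\le Cr^{-2}\omega(I')\le\theta/2.
$$
So this free wave has modulus at least $\theta/2$ on $V_k\cap(I'\times M)$. The ratio $(D/A)/(\theta/2)=256D$ does not depend on $A$. By Lemma 3, $V_k\cap(I'\times M)$ is covered by $O(1)$ cylinders $Q=J\times B(y,r)$ with $J\subset I'$ and $|J|\le2r^2$.

**Step 4: the gain on each cylinder.** On $V_k$, (2.4) gives
$$
|\ell|\le\tfrac23|u|+C\log A\le\tfrac34|u|.
$$
Thus $|u|\le4(|u|-|\ell|)_+$ there. Lemma 6 and (5.3) yield
$$
\nu(V_k\cap Q)\lesssim r^2A^{-1/2}+A^{1/2}\omega(I')+r\,\nu(I'\times M)
\lesssim A^{-1/2}\big(r^2+\nu(I'\times M)\big).
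$$
Sum over the $O(1)$ cylinders for each $I'$, and then over $I'$. This gives $\nu(V_k)\lesssim A^{-1/2}(nr^2+Z)$. By (5.4), this is (5.2). ∎

## 6. Stability and global well-posedness

### Proof of Theorem 2

Let $v=u-w$ and $\mu=\max_I\|v\|_2^2$. We may assume $\mu>0$. Let $k_0\ge0$ be the least integer with $4^{-k_0}\le\mu$. Since $\mu\le4E$, we have $4^{k_0}\mu\le4E$.

By (2.2), $\|P_{\le k_0}v\|_\infty\lesssim1$. By (2.4) with $K=1$, $\|P_{\le k_0}w\|_\infty\le\|w\|_\infty+C$. Therefore
$$
\|P_{\le k_0}u(t)\|_\infty\le\|w(t)\|_\infty+C_E.
$$
Put $R(t)=R_1+4\|w(t)\|_\infty$ with $R_1\ge\max(R_0,4C_E)$. Then $\int_Ie^{2R^2}\le e^{4R_1^2}\eta$. So Proposition 7 applies as soon as $e^{4R_1^2}\eta\le1$.

Since $|w|\le R$,
$$
F(u)-F(w)=\big(F_R^\flat(u)-F_R^\flat(w)\big)+F_R^\sharp(u).
$$
Moreover $|v|\le2|u|$ wherever $F^\sharp_R(u)\ne0$. By (4.1),
$$
\Big|\frac d{dt}\|v\|_2^2\Big|=2\Big|\operatorname{Im}\int(F(u)-F(w))\bar v\Big|\le Ce^{2R^2}\mu+4\int|F_R^\sharp(u)||u|.
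$$
Integrating and using Proposition 7, we get
$$
\mu\le\min_I\|v\|_2^2+C\big(e^{4R_1^2}\eta+R_1^{-1/2}\big)\mu.
$$
Choose $R_1$ large and then $\eta$ small, both depending only on $E$. The last term is then at most $\mu/2$. ∎

### Proof of Theorem 1(a)

**Uniqueness.** Let $w$ be a regular solution and $u$ any solution on a compact interval. By (3.1), the energy bounds of Theorem 2 hold for some $E$. By (3.2), the interval splits into finitely many pieces on which the theorem applies. So $u=w$ if they agree at one time.

**Global existence.** Let $u$ be the maximal regular solution on $[0,T^*)$, and suppose $T^*<\infty$. By Lemma 5, $\mathcal E(u(t))$ is constant.

The set $\{u(t):0\le t<T^*\}$ is precompact in $L^2$. For closed $M$ this is Rellich's theorem. On $\mathbb R^2$ we also need tightness. It follows from
$$
\Big|\frac d{dt}\int\zeta(x/\rho)|u|^2\Big|\lesssim\rho^{-1},
$$
where $\zeta$ is a smooth cutoff to the exterior of the unit ball.

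Choose $t_n\uparrow T^*$ with $u(t_n)\to u_*$ in $L^2$. Then $u_*\in H^1$. Lemma 5 gives a regular solution $w$ on a compact neighbourhood of $T^*$ with $w(T^*)=u_*$.

Fix $E\ge1$ bounding $\mathcal E(u)$ and $\|w\|_{H^1}^2$. By (3.2), there is $\tau>0$ with
$$
\int_{T^*-\tau}^{T^*}e^{64\|w\|_\infty^2}dt\le\eta(E).
$$
Theorem 2 gives
$$
\max_{[T^*-\tau,\,t_n]}\|u-w\|_2^2\le2\|u(t_n)-w(t_n)\|_2^2\longrightarrow0.
$$
Hence $u=w$ on $[T^*-\tau,T^*)$, and $w$ extends $u$ past $T^*$ as a regular solution. This is a contradiction. Negative times follow from the symmetry $u(t)\mapsto\bar u(-t)$.

**Dependence on the data.** Cover the compact set $u([-T,T])$ by finitely many of the balls in Lemma 5, and iterate that lemma.

**Higher regularity.** For $s>1$ the equation is locally well-posed in the algebra $H^s$. By uniqueness, the $H^s$ solution is $u$. The product estimate $\|gh\|_{H^s}\lesssim\|g\|_\infty\|h\|_{H^s}+\|h\|_\infty\|g\|_{H^s}$ and the power series of $F$ give
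$$
\|F(u)\|_{H^s}\lesssim_s e^{C_s\|u\|_\infty^2}\|u\|_{H^s}.
$$
By (3.2) and Gronwall's inequality, the $H^s$ norm stays bounded on bounded time intervals. ∎

**Remark.** Let $M$ be closed and satisfy (S). For $d=2$ and $\alpha=1$, the full-measure set of global data in [CM] can be replaced by all of $H^s$. Theorem 2 also shows that the flow is continuous on the $L^2$-compact set $\{\mathcal E\le E\}$. By the Krylov–Bogolyubov argument, every weak limit of the long-time averages along any trajectory is thus an invariant probability measure carried by $H^1$.

## 7. Scattering: proof of Theorem 1(b)

Let $M=\mathbb R^2$ and let $u\ne0$ be a global solution. It suffices to consider $t\ge0$. We use two known results.

- **Interaction Morawetz estimate** [CGT, PV]:
$$\|u\|_{L^4_tL^8_x}^4\lesssim\|u\|_{L^\infty L^2}^3\|\nabla u\|_{L^\infty L^2}.$$
The nonlinearity enters its proof only through the sign condition $|z||F(z)|-G(z)\ge0$, which holds because $f$ is increasing. See also [IMMN]. By Theorem 1(a), the estimate passes from smooth solutions to $H^1$ solutions.
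- **Dodson's theorem** [Do]: solutions of $i\partial_tU+\Delta U=\lambda|U|^2U$ with data in $L^2(\mathbb R^2)$ are global, and $\|U\|_{L^4_{t,x}}\le C(\|U(0)\|_2)$.

Put
$$
q(t)=\int(1+|u|)|F(u)|\,dx,\qquad q_j=\int_j^{j+1}q,\qquad m_j=\|u\|_{L^4([j,j+1];L^8)}.
$$
Then $(m_j)\in\ell^4$.

**Step 1: $(q_j)\in\ell^N$ for some $N\in(1,\infty)$.** For $k\ge0$ let $R(t)=R_0+4\|P_{\le k}u(t)\|_\infty$. By (2.3), $R^2\lesssim1+k$. By (2.4) and Young's inequality, $R\lesssim1+2^{k/4}\|u\|_8$. Use the second bound when $2^{k/4}\|u\|_8\le1$ and the first otherwise. This gives
$$
e^{2R(t)^2}\le C_1\big(1+2^{C_1k}\|u(t)\|_8\big),\tag{7.1}
$$
with $C_1\ge2$ independent of $k$.

For large $j$, take the largest $k\ge0$ with $2^{C_1k}m_j\le1$. Then $\int_Je^{2R^2}\le2C_1|J|^{3/4}$ for every interval $J\subset[j,j+1]$. Proposition 7, applied on $O(1)$ subintervals, gives
$$
\int_j^{j+1}\!\!\int(1+|u|)|F_R^\sharp(u)|\lesssim4^{-k}\lesssim m_j^{2/C_1}.
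$$
For the other part, $(1+|u|)|F_R^\flat(u)|\lesssim e^{2R^2}|u|^3$ and $\|u\|_3^3\le\|u\|_2^{5/3}\|u\|_8^{4/3}\lesssim\|u\|_8$. By (7.1), this part contributes $O(m_j+2^{C_1k}m_j^2)=O(m_j)$. Hence $q_j\lesssim m_j^{2/C_1}$ for large $j$.

**Step 2: good starting times.** By the Hardy–Littlewood weak-type inequality, there is $t_j\in[j,j+1]$ such that
$$
\int_{t_j-\tau}^{t_j}q\le\varepsilon_j\tau\quad(0<\tau\le1),\qquad\varepsilon_j=C(q_{j-1}+q_j)\to0.\tag{7.2}
$$
We claim that for each $\eta>0$ and all large $j$ we can write $u(t_j)=g+g'$ with
$$
\|g\|_{H^1}\le\eta,\qquad\|e^{is\Delta}g'\|_\infty\le\eta\sqrt{\log(9/s)}\quad(0<s\le3).\tag{7.3}
$$

Choose a Schwartz function $\phi$ with $\|u_0-\phi\|_{H^1}\le\eta/2$. For $0<\tau\le\delta\le e^{-4}$ put $a(\tau)=\frac12\sqrt{\log(1/\tau)}$. Define
$$
g=e^{it_j\Delta}(u_0-\phi)-i\int_0^\delta e^{i\tau\Delta}F^\flat_{a(\tau)}(u(t_j-\tau))\,d\tau.
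$$
By (4.1), the integrand has $H^1$ norm $O(\tau^{-1/2})$. Fix $\delta$, independently of $j$, so small that $\|g\|_{H^1}\le\eta$.

Let $g'=u(t_j)-g$. Duhamel's formula and the dispersive estimate give
$$
\|e^{is\Delta}g'\|_\infty\lesssim\frac{\|\phi\|_1}{t_j}+\int_\delta^{t_j}\frac{q(t_j-\tau)}{\tau}\,d\tau+\int_0^\delta\frac{q(t_j-\tau)}{(s+\tau)\,a(\tau)}\,d\tau.
$$
The second term is at most $C_\delta\sum_{0\le i\le j}q_i/(1+j-i)$. This is a convolution of an $\ell^N$ sequence with an $\ell^{N'}$ sequence, so it tends to zero. By (7.2) and a dyadic decomposition in $\tau$, the third term is
$$
\lesssim\varepsilon_j\sum_{n\ge1}n^{-1/2}\min(1,2^{-n}/s)\lesssim\varepsilon_j\sqrt{\log(9/s)}.
$$
This proves (7.3).

**Step 3: no concentration at large times.** The function $h(t)=u(t)-e^{i(t-t_j)\Delta}g'$ solves the linear equation with datum $g$ and forcing $F(u)$. Suppose that $T\le t_j+3$ and
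$$
\|F(u)\|_{L^1([t_j,T];H^1)}\le\eta.\tag{7.4}
$$
Lemma 4 and (7.3) give $\int_{t_j}^Te^{c\|u\|_\infty^2/\eta^2}dt\lesssim1$, with constants independent of $\eta$ and $j$. By (3.3), the left side of (7.4) is then $O(\eta^2)$ for small $\eta$.

Fix $\eta$ small. By continuity in $T$, (7.4) holds with $T=t_j+3$ for all large $j$. For $t\in[j+2,j+3]\subset[t_j+1,t_j+3]$ we therefore have
$$
|u|\le|h|+2\eta,\qquad\|h\|_{H^1}\le2\eta.
$$
In particular $|u|\le2|h|$ wherever $|u|\ge1$. Trudinger's inequality for large times, and (3.1) for bounded times, give
$$
\sup_{t\ge0}\int_{|u|\ge1}e^{8|u|^2}dx<\infty.\tag{7.5}
$$

**Step 4: conclusion.** By Cauchy–Schwarz and (7.5),
$$
\int_{|u|\ge1}e^{4|u|^2}dx\le C(u)\,|\{|u|\ge1\}|^{1/2}\le C(u)\|u\|_8^4.
$$
Also $\|u\|_5^5\le\|u\|_2\|u\|_8^4$. Hence
$$
\int_0^\infty\!\!\int\Big(|u|^5+\mathbf 1_{|u|\ge1}e^{4|u|^2}\Big)<\infty.\tag{7.6}
$$
The function $\mathcal R=F(u)-\lambda(1-\sigma)|u|^2u$ is $O(|u|^5)$ for $|u|\le1$ and $O(e^{2|u|^2})$ otherwise. So $\mathcal R\in L^{4/3}_{t,x}$.

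We deduce that $u\in L^4_{t,x}$. If $\sigma=1$, this is the Strichartz estimate. If $\sigma=0$, we perturb off the cubic equation, as in [TVZ, Az]. Let $U$ solve that equation with $U(T)=u(T)$. Split $[T,\infty)$ into intervals $J$ on which $\|U\|_{L^4_{t,x}}$ is small. By Dodson's theorem, their number is bounded independently of $T$. On each $J$,
$$
\|u-U\|_{L^\infty L^2\cap L^4}\lesssim\|(u-U)(\inf J)\|_2+\big(\|U\|_{L^4}^2+\|u-U\|_{L^4}^2\big)\|u-U\|_{L^4}+\|\mathcal R\|_{L^{4/3}}.
$$
The last term is arbitrarily small for large $T$. A continuity argument and induction over the intervals give $u\in L^4_{t,x}$.

Together with (7.6), this shows that $DF(u)\in L^2_{t,x}$. On any compact interval $J$, the norm $\|u\|_{L^4(J;W^{1,4})}$ is finite because $u$ is regular. The Strichartz estimate gives
$$
\|u\|_{L^4(J;W^{1,4})}\lesssim1+\|DF(u)\|_{L^2(J\times\mathbb R^2)}\|u\|_{L^4(J;W^{1,4})}.
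$$
Split $[0,\infty)$ into finitely many intervals on which $\|DF(u)\|_{L^2_{t,x}}$ is small. We obtain $u\in L^4W^{1,4}$ and $F(u)\in L^{4/3}W^{1,4/3}$. By the dual Strichartz estimate,
$$
u_+=u_0-i\int_0^\infty e^{-it\Delta}F(u(t))\,dt
$$
converges in $H^1$, and $\|u(t)-e^{it\Delta}u_+\|_{H^1}\to0$. ∎
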